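\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\PP}{\mathbb P}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[The Specht property for $\var(\W_1)$]{The Specht property for the variety generated by the Witt algebra $\W_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we solve the Specht problem for the variety generated by the Lie algebra $\W_1$ of vector fields on the line, in characteristic zero: every Lie algebra satisfying the identities of $\W_1$ has a finite basis of identities. This applies to all Lie algebras with a Wronskian bracket, to the commutator algebras of all Novikov algebras, and to all semiprime Lie algebras satisfying the standard identity of degree five. The proof starts by recovering multiplication operators from the action of vector fields on a twisted module over the Weyl algebra. We also prove that any Lie algebra whose cocharacter has a bounded number of boxes below the second row has a finite basis of identities.
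\end{abstract}
\maketitle

\noindent{\em 2020 Math. Subj. Class.:} 17B01, 17B66, 16R10, 17D25

\section{Introduction}

In 1987, A. Kemer \cite{Ke} answered a question of Specht by showing that every associative algebra of characteristic zero has a finite basis of identities. For Lie algebras the answer is negative in positive characteristic. In characteristic zero the problem is open, see the survey \cite{Dr}. A variety is said to have the \emph{Specht property} if each of its subvarieties, itself included, is defined by finitely many identities. Razmyslov \cite{R1,R2} established this property for the variety generated by $\fsl_2$, Krasil'nikov \cite{Kr} for varieties with nilpotent commutator subalgebra, and Iltyakov \cite{Il} for varieties generated by finite-dimensional Lie algebras.

The variety $\var(\W_1)$ generated by the Witt algebra $\W_1=\operatorname{Der}\C[z]$ is not covered by these results. Its cocharacter was found by Molev \cite{Mo}. Mishchenko \cite{Mi} showed that it contains solvable algebras whose commutator subalgebra is not nilpotent. Pogudin and Razmyslov \cite{PR} showed that it contains all semiprime Lie algebras satisfying the standard identity of degree five. Its free algebras have recently been identified with algebras of invariant operations on vector fields \cite{MS,DMS}. The closest result to ours is the Specht property of Novikov algebras, due to Dotsenko, Ismailov and Umirbaev \cite{DIU}.

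The purpose of this paper is to prove that $\var(\W_1)$ has the Specht property.

Our starting point is the method of Tan and Zhao \cite{TZ}. They twist a module over the Weyl algebra by letting $a\partial$ act as $a\partial+\beta a'$. For $\beta\ne0,1$ they recover multiplication by functions from the enveloping algebra, so that every Lie submodule is also a module over functions. The adjoint module is the case $\beta=-1$. Applied to generic vector fields, the method shows that ideals of identities are modules over an algebra of Wronskians, a fact which in this form goes back to Razmyslov \cite{R3}. We use these multiplications twice: to push every proper subvariety into a nilpotent thickening of $\var(\fsl_2)$, and then to reduce to Young diagrams with two long rows.

Several other tools are borrowed. The induction on alternating sets is Kemer's. The absorption of traces by such sets is due to Razmyslov and Zubrilin \cite{R3,Zu}. Substitutions acting as power sums are a familiar device in finite basis proofs. Recovered multiplications are combined with the Artin--Rees lemma in \cite{FKK}, for tensor products of density modules.

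\vskip 5pt
We work over $\C$; other fields are treated after Theorem \ref{main}. We identify $\W_1$ with $\C[z]$, with bracket $[a,b]=ab'-a'b$. Let $V$ be the vector space spanned by a countable set of \emph{variables}, and let $L$ be the free Lie algebra on $V$. Put $L_{\ge2}=[L,L]$, and let $H=L/[L_{\ge2},L_{\ge2}]$ be the free metabelian Lie algebra.

Endomorphisms of $L$, or \emph{substitutions}, act diagonally on $L^{\otimes m}$. A \emph{T-module} is a subquotient, with respect to this action, of a finite direct sum of tensor powers of $L$. Submodules of a T-module are multigraded and are generated by multilinear elements. They are stable under every derivation $\eta$ of $L$, as one sees from the substitutions $y\mapsto y+t\eta(y)$, $t\in\C$. In particular the submodules of $L$ are the T-ideals. A multilinear element of degree $m$ in a T-module $M$ defines a homomorphism $L^{\otimes m}\to M$.

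As a $GL(V)$-module, $M$ is a direct sum of Schur modules $S_\lambda V$, and we say that these partitions $\lambda$ \emph{occur} in $M$. Put
$$t_1(\lambda)=|\lambda|-\lambda_1,\qquad t_2(\lambda)=|\lambda|-\lambda_1-\lambda_2 .$$
For disjoint finite sets $X,Y$ of variables, let $M(X;Y)$ be the space of elements which involve only $X\cup Y$ and are linear in each variable of $Y$. It is an exact functor of $M$. We write $M(X)=M(X;\emptyset)$.

Suppose that the partitions occurring in $M$ have at most $|X|$ rows. Consider all elements multilinear in $Y$ as a representation of the general linear group of the remaining variables. By the branching rule its constituents also have at most $|X|$ rows. So each subrepresentation is generated by its intersection with $M(X;Y)$. We call this the \emph{restriction principle}.

\vskip 5pt
The paper is arranged in the following way. In section 2 we show that a finitely generated T-module is noetherian if $t_2$ is bounded on it (Theorem \ref{two}). In section 3 we use the twisted action to prove the descending chain condition for subvarieties of $\var(\W_1)$ (Theorem \ref{relative}). These two sections are the main part of the proof. It remains to see that $\var(\W_1)$ itself is defined by finitely many identities. We do this in section 4, by a computation with $\fsl_n$-modules on projective space, and obtain the Specht property (Theorem \ref{main}). We finish with a consequence for arbitrary Lie algebras (Corollary \ref{cor}) and some examples.

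\section{Noetherian T-modules}

In this section we prove a chain condition which does not involve $\W_1$. We begin with diagrams having one long row.

\begin{lemma}\label{one}
Let $N_1\subset N_2\subset\cdots$ be submodules of a T-module, with union $N$, and let $p\ge0$. For large $i$, no partition $\lambda$ with $t_1(\lambda)\le p$ occurs in $N/N_i$.
\end{lemma}

\begin{proof}
Fix a variable $v\notin Y$. For $y\in Y$ let $x_y$ be the derivation which sends $y$ to $[v,y]$ and kills the other variables. These derivations commute. A nonzero Lie monomial in $v$ alone equals $v$, so $L^{\otimes m}(\{v\};Y)$ is a finitely generated module over $\C[x_y:y\in Y]$. Hence the chain $N_i(\{v\};Y)$ stabilizes for each $Y$. It remains to note that $S_\lambda V$ has a nonzero vector of weight $(\lambda_1,1^{t_1(\lambda)})$.
\end{proof}

For $a\in X$ and $j\ge1$, let $\eta_{a,j}$ be the derivation sending every variable $y$ to $(\ad a)^jy$.

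\begin{lemma}\label{meta}
The space $H^{\otimes m}(X;Y)$ has a finite filtration, stable under all $\eta_{a,j}$, with the following property. On each quotient the $\eta_{a,j}$ generate a finitely generated commutative algebra, over which the quotient is a finite module.
\end{lemma}

\begin{proof}
On $H/H_{\ge2}=V$ the operator $\eta_{a,j}$ is zero. On $H_{\ge2}$ the operators $\ad y$ commute with each other and with $\eta_{a,j}$. For variables $y_1,y_2$ we have
$$\eta_{a,j}[y_1,y_2]=(\ad a)^{j-1}\big([[a,y_1],y_2]+[y_1,[a,y_2]]\big)=(\ad a)^j[y_1,y_2].$$
Thus $\eta_{a,j}=(\ad a)^j$ on $H_{\ge2}$.

Filter each factor by $H\supset H_{\ge2}$. The resulting quotients have the form $(H_{\ge2}^{\otimes p}\otimes V^{\otimes(m-p)})(X;Y)$. This is a finite module over $S(\C X)^{\otimes p}$, and $\eta_{a,j}$ acts on it as the power sum $a_{(1)}^j+\dots+a_{(p)}^j$. The algebra generated by these power sums is generated by those with $j\le p$, and every $a_{(i)}$ is integral over it.
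\end{proof}

An element has \emph{type $(s,\nu)$} if it is multilinear and alternating in each of $s$ triples and $\nu$ pairs of variables, all disjoint. It may depend arbitrarily on further variables. By Young's rule, $S_\lambda V$ has a nonzero element of type $(s,\nu)$ if and only if $|\lambda|\ge3s+2\nu$ and the conjugate partition dominates $(3^s,2^\nu,1,\dots,1)$. We record three consequences.
\begin{enumerate}[(a)]
\item If $t_2<s$ on $M$, then all elements of type $(s,0)$ in $M$ vanish.
\item If all elements of type $(0,\nu)$ in $M$ vanish, then $t_1\le2\nu$ on $M$.
\item If all elements of type $(s,\nu)$ in $M$ vanish, then the partitions occurring in $M$ have at most $3s+2\nu$ rows.
\end{enumerate}

We write $p=p_1\wedge p_2$ and $q=q_1\wedge q_2$ for alternating pairs of arguments, and put $a\cdot p=[a,p_1]\wedge p_2+p_1\wedge[a,p_2]$.

\begin{lemma}\label{rel}
Let $M$ be a T-module in which all elements of type $(s+1,\nu)$ vanish. Let $f\in M$ and $a,b\in L$.
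\begin{enumerate}[(i)]
\item If $f=f(p;q)$ has type $(s,\nu)$ in the other variables, then
$$f(a\cdot p;q)=f(p;a\cdot q).$$
\item If $f=f(p;y)$ is linear in $y$ and has type $(s,\nu)$ in the other variables, then
$$f(p;[a,b])=f(a\cdot p;b)-f(b\cdot p;a).$$
\item If $s\ge1$ and $f=f(y_1\wedge y_2\wedge y_3;p)$ has type $(s-1,\nu+1)$ in the other variables, then
$$f=f(p\wedge y_3;y_1\wedge y_2)+f(p\wedge y_1;y_2\wedge y_3)+f(p\wedge y_2;y_3\wedge y_1).$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $a,b$ are new variables. Let $g(p;q)$ have type $(s,\nu)$ in the other variables. In
$$\Lambda^2\otimes\Lambda^2=S_{(2,2)}\oplus S_{(2,1,1)}\oplus S_{(1^4)}$$
the last two summands contain elements of type $(1,0)$. So $g$ factors through $S_{(2,2)}$. Therefore $g(p;q)=g(q;p)$, and $g=0$ as soon as $g(p;p)=0$.

(i) Apply this symmetry first to $f(a\cdot p;q)$ and then to $f$. We get $f(a\cdot p;q)=f(a\cdot q;p)=f(p;a\cdot q)$.

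(ii) The difference of the two sides has the form $g(p;a\wedge b)$. With $y=[p_1,p_2]$ we have
$$g(p;p)=f(p_1\wedge p_2;y)-f(p_1\wedge y;p_2)-f(y\wedge p_2;p_1).$$
If $y$ is regarded as a variable, the right side is alternating in $p_1,p_2,y$, so it is zero.

(iii) This is the exchange relation in the first summand of
$$\Lambda^3\otimes\Lambda^2=S_{(2,2,1)}\oplus S_{(2,1^3)}\oplus S_{(1^5)}.$$
The other summands contain elements alternating in four variables. Every constituent of $\Lambda^4\otimes\Lambda^2$ contains an element of type $(2,0)$. Using one of the $\nu+1$ remaining pairs, we see that $f$ vanishes on these two summands.
\end{proof}

For the next two lemmas fix $s,\nu\ge0$. Put $\mu=\nu+3(s+1)$, and fix a set $X$ of $3(s+1)+2\nu$ variables. By (c), the restriction principle applies to every T-module without nonzero elements of type $(s+1,\nu)$.

\begin{lemma}\label{fg}
Let $M$ be a finitely generated T-module in which all elements of type $(s+1,\nu)$ vanish. Then the submodule generated by the elements of type $(s,\mu)$ is finitely generated.
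\end{lemma}

\begin{proof}
Let $Y=\{y_1,\dots,y_l\}$ be divided into $s$ triples and $\mu$ pairs, and let $\Alt$ denote alternation in each of them. By the restriction principle, the submodule is generated by $\mathcal K=\Alt M(X;Y)$. Since $M$ is finitely generated, $\mathcal K$ is spanned by elements
\begin{equation}\label{span}
\Alt\,g(u_1y_1,\dots,u_ly_l,b_1,\dots,b_m).
\end{equation}
Here $g$ runs over a finite set of multilinear elements, each $u_i$ is a product of operators $\ad a$ with $a\in X$, and $b_j\in L(X)$.

For $a\in L(X)$ let $\delta(a)$ be the derivation which acts as $\ad a$ on the first pair in $Y$ and kills the other variables. It preserves $\mathcal K$. By Lemma \ref{rel}(ii), modulo $\sum_a\delta(a)\mathcal K$ the element \eqref{span} depends only on the images of the $u_i$ in $S(\C X)$ and on the linear parts of the $b_j$. Thus a finite free $S(\C X)^{\otimes l}$-module maps onto $\mathcal K/\sum_a\delta(a)\mathcal K$.

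For $a\in X$ let $\zeta_{a,j}$ be the derivation which acts as $(\ad a)^j$ on $Y$ and kills $X$. It commutes with $\Alt$, and on the expressions \eqref{span} it corresponds to multiplication by $a_{(1)}^j+\dots+a_{(l)}^j$. The ring $S(\C X)^{\otimes l}$ is finite over these power sums. Hence every homogeneous element of $\mathcal K$ of large degree lies in $\sum\delta(a)\mathcal K+\sum\zeta_{a,j}\mathcal K$. Such an element is a consequence of elements of $\mathcal K$ of smaller degree.
\end{proof}

\begin{lemma}\label{cover}
Let $K$ be the quotient of $(\Lambda^3L)^{\otimes s}\otimes(\Lambda^2L)^{\otimes\mu}\otimes L^{\otimes m}$ by the submodule generated by the elements of type $(s+1,\nu)$. Then $K$ is noetherian.
\end{lemma}

\begin{proof}
We refer to the tensor factors as triple, pair and single slots. Filling them with distinct variables gives a generator of $K$ of type $(s,\mu)$. We apply Lemma \ref{rel} to this generator and then substitute.

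For $a\in L$, the action of $\ad a$ on one slot descends to $K$. Indeed, when $a$ is a new variable this action preserves types, and the general case follows by substitution. By Lemma \ref{rel}(i) all pair slots give the same operator, which we call $\chi(a)$. Computing on two different slots shows that the $\chi(a)$ commute. Hence $\chi(L_{\ge2})=0$. It follows that $\chi(a)$ commutes with every derivation $\eta$ with values in $L_{\ge2}$, because $[\eta,\chi(a)]=\chi(\eta a)$.

\vskip 5pt
{\bf Claim 1.} The module $K/\chi(V)K$ is a quotient of a tensor power of $H$.

We compute modulo $\chi(V)K$. By Lemma \ref{rel}(ii), a tensor vanishes if a single slot or a pair slot has an entry in $L_{\ge2}$. By Lemma \ref{rel}(iii), it therefore vanishes if a triple slot has two entries in $L_{\ge2}$. For $b,c\in L_{\ge2}$ write
$$a_1\wedge a_2\wedge[b,c]=(\ad b)(a_1\wedge a_2\wedge c)-[b,a_1]\wedge a_2\wedge c-a_1\wedge[b,a_2]\wedge c .$$
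The last two terms give zero. So does the first: applying $\ad y$ to a triple slot of the generator gives an element of type $(s,\mu)$, and Lemma \ref{rel}(ii) applies to the new variable $y$. This proves Claim 1.

\vskip 5pt
Let $Y$ consist of $s+1$ pairs of variables $p^0,\dots,p^s$. Let $P\subset K(X;Y)$ be the space of elements alternating in each of these pairs.

\vskip 5pt
{\bf Claim 2.} The space $P$ is a noetherian module over the algebra generated by the operators $\eta_{a,j}$ and $\chi(a)$, $a\in X$.

Put $Q=\bigoplus_{Y_0\subset Y}K(X;Y_0)$. For $y\in Y$, let $\chi(y)$ act as zero on the summands with $y\in Y_0$. By Claim 1 and Lemma \ref{meta}, the quotient $Q/\sum_{a\in X\cup Y}\chi(a)Q$ is noetherian over the $\eta_{a,j}$. Filter $Q$ by the powers of the ideal generated by the central operators $\chi(a)$, $a\in X\cup Y$. The associated graded module is noetherian by Hilbert's basis theorem. The filtration is finite in each degree, so $Q$ has the ascending chain condition on graded submodules. Taking leading components gives it for all submodules. Since $P$ is a submodule killed by $\chi(Y)$, Claim 2 follows.

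\vskip 5pt
For $a\in X$ let $\delta_i(a)$ be the derivation which acts as $\ad a$ on the pair $p^i$ and kills the other variables. It preserves $P$.

\vskip 5pt
{\bf Claim 3.} We have $\prod_{i=0}^s(\delta_i(a)-\chi(a))=0$ on $P$.

The space $P$ is spanned by alternations of tensors whose entries are Lie monomials. In such a tensor the variables of $Y$ occupy at most $2(s+1)$ slots. So there are $s+1+\nu$ pair slots free of $Y$. It suffices to treat the case where these slots contain pairs of new variables. Call the first $s+1$ of these pairs $q^0,\dots,q^s$.

In the $i$-th factor of the product, compute $\chi(a)$ on the slot of $q^i$. This factor then replaces $p^i\otimes q^i$ with
$$a\cdot p^i\otimes q^i-p^i\otimes a\cdot q^i .$$
By Lemma \ref{rel}(i) with $s=\nu=0$, this tensor lies in the submodule of $\Lambda^2L\otimes\Lambda^2L$ generated by the elements of type $(1,0)$. There are $s+1$ factors, and $\nu$ new pairs remain untouched. So the result is a sum of substitution instances of elements of type $(s+1,\nu)$. This proves Claim 3.

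\vskip 5pt
Let $\mathcal A\subset\operatorname{End}P$ be the algebra generated by the $\eta_{a,j}$ and $\delta_i(a)$. By Claim 3, the algebra $\mathcal A[\chi(X)]$ is generated as an $\mathcal A$-module by finitely many central elements. The theorem of Formanek and Jategaonkar \cite{FJ} says that a noetherian module over such an extension is noetherian over the subring. By Claim 2, $P$ is therefore a noetherian $\mathcal A$-module.

Now let $N_1\subset N_2\subset\cdots$ be submodules of $K$, with union $N$. Each $N_i\cap P$ is $\mathcal A$-stable, so $N\cap P=N_i\cap P$ for some $i$. By the restriction principle, all elements of type $(0,s+1)$ in $N/N_i$ vanish. By (b) and Lemma \ref{one}, the chain stabilizes.
\end{proof}

Combining these lemmas, we obtain the following

\begin{theorem}\label{two}
A finitely generated T-module on which $t_2$ is bounded is noetherian.
\end{theorem}

\begin{proof}
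By (a), it suffices to treat finitely generated modules $M$ in which all elements of some type $(s,\nu)$ vanish. We use induction on $s$. The case $s=0$ follows from (b) and Lemma \ref{one}.

Suppose that all elements of type $(s+1,\nu)$ vanish. Let $N$ be the submodule generated by the elements of type $(s,\mu)$. Alternation is a projection, so $M/N$ has no nonzero element of that type, and it is noetherian by induction. By Lemma \ref{fg} and linearization, $N$ is a finite sum of homomorphic images of modules $K$ as in Lemma \ref{cover}. Hence $N$ is noetherian too.
\end{proof}

\section{Subvarieties of $\var(\W_1)$}

Let $J=\C[y,y',y'',\ldots]$ be the algebra of differential polynomials in all the variables $y$, with bracket $[a,b]=ab'-a'b$. Let $F\subset J$ be the Lie subalgebra generated by $V$. A differential polynomial vanishing on $\C[z]$ is zero. So $F=L/T$, where $T$ is the ideal of identities of $\W_1$, and the subvarieties of $\var(\W_1)$ correspond to the submodules of $F$. Substitutions and derivations of $L$ act on $J$ and commute with differentiation. In this section, products and powers of subspaces are taken in the commutative algebra $J$.

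Put
$$w(a,b,c)=\begin{vmatrix}a&b&c\\a'&b'&c'\\a''&b''&c''\end{vmatrix},\qquad
\omega(a,b,c)=w(a,b,c)'=\begin{vmatrix}a&b&c\\a'&b'&c'\\a'''&b'''&c'''\end{vmatrix}.$$
Let $\fc\subset J$ be the algebra without unit generated by $w(F,F,F)$, and let $\Omega$ be the span of $\omega(F,F,F)$. The next lemma is the form of \cite[Lemma 1]{TZ} which makes sense for generic vector fields; see also \cite{R3}.

\begin{lemma}\label{twist}
Let $D_\beta(a)=a\partial+\beta a'$, where $\beta\in\C$. Then
$$\sum_{\sigma\in S_3}\sgn(\sigma)D_\beta(a_{\sigma(1)})D_\beta(a_{\sigma(2)})D_\beta(a_{\sigma(3)})=\beta(1-\beta)\,w(a_1,a_2,a_3).$$
Consequently $\fc I\subset I$ for every ideal $I$ of the Lie algebra $F$.
\end{lemma}

\begin{proof}
Take $a_i=e^{x_iz}$ and apply the left side to $e^{x_0z}$. The resulting coefficient is a homogeneous cubic polynomial in $x_0,\dots,x_3$ which is skew in $x_1,x_2,x_3$. So it is a constant multiple of the Vandermonde determinant, and the operator is a constant multiple of $w$. Taking $1,z,z^2/2$ for the $a_i$ and applying the operator to $1$, we find the constant $\beta(1+\beta)-2\beta^2$. Finally, $\ad a=D_{-1}(a)$.
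\end{proof}

For $a,b\in F$ and $c\in\fc$ we have $abc'=[a,cb]-c[a,b]\in F$. So $\Omega F^2\subset F$, and the spaces
$$I_k=\Omega^kF^{k+1},\qquad k\ge0,$$
form a descending chain of submodules of $F=I_0$. Each is generated by one multilinear element.

\begin{proposition}\label{cofinal}
Every nonzero submodule $I$ of $F$ contains some $I_k$.
\end{proposition}

\begin{proof}
Take a nonzero multilinear element of $I$. It has the form
$$f=\sum_{|\alpha|=k}\gamma_\alpha\,y_0^{(\alpha_0)}\cdots y_k^{(\alpha_k)},\qquad\gamma_\alpha\in\C,$$
and it defines a multilinear map on $F$ with values in $I$. If $g$ is any such map and $c\in\fc$, then by Lemma \ref{twist} so is
$$(\Delta_i^cg)(a_0,\dots,a_k)=g(a_0,\dots,ca_i,\dots,a_k)-c\,g(a_0,\dots,a_k).$$
The operation $\Delta_i^c$ lowers the differential order in the $i$-th argument. Choose $\alpha$ with $\gamma_\alpha\ne0$. For each $i$ apply $\alpha_i$ such operations to the $i$-th argument, using arbitrary Wronskians $c_1,\dots,c_k$. All other monomials of $f$ are killed, and we obtain
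$$\alpha_0!\cdots\alpha_k!\,\gamma_\alpha\,c_1'\cdots c_k'\,a_0\cdots a_k\in I .$$
Thus $I_k\subset I$.
\end{proof}

It remains to study the layers $M_k=I_k/I_{k+1}$. Let us first consider $\bar F=M_0$. Razmyslov \cite{R1} proved that the identities of $\fsl_2$ follow from
\begin{gather}
\sum_{\sigma\in S_4}\sgn(\sigma)\ad y_{\sigma(1)}\ad y_{\sigma(2)}\ad y_{\sigma(3)}\ad y_{\sigma(4)}\,(y_0)=0,\label{st}\\
(\ad v)^3[y_1,y_2]-[(\ad v)^3y_1,y_2]-[y_1,(\ad v)^3y_2]=0.\label{sl}
\end{gather}
The left side of \eqref{st} is zero in $F$, since alternation in four variables requires at least six derivatives. The left side of \eqref{sl} equals $3v^2\omega(v,y_1,y_2)\in I_1$. Indeed, both expressions are independent of the choice of a local coordinate, so we may take $v=1$ and $y_i=e^{x_iz}$. Then both have coefficient $3\kappa(x_1,x_2)$, where
$$\kappa(x_1,x_2)=x_1x_2(x_2^2-x_1^2).$$
Conversely, $I_1$ vanishes on $\fsl_2=\langle1,z,z^2\rangle$. Hence $\bar F$ is the free algebra of $\var(\fsl_2)$. In particular its partitions have at most three rows.

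For a finite set $X$ let $R$ be the algebra of $SL_2$-invariant polynomials on $\fsl_2^X$. Then $\bar F(X)$ is contained in the finite $R$-module of equivariant polynomial maps $\fsl_2^X\to\fsl_2$. The algebra $\fc(X)$ acts on $\bar F(X)$ through its image $\bar\fc$ in $R$, and $w$ becomes a determinant on $\fsl_2$.

\begin{lemma}\label{sltwo}
The algebra $\bar\fc$ is an ideal of $R$. For each $n$, the function $t_1$ is bounded on $\bar F/\fc^n\bar F$.
\end{lemma}

\begin{proof}
By the first fundamental theorem for $SO_3$, the algebra $R$ is generated by determinants and by the Killing forms $(y_i,y_j)$. With $u=\ad y_i\ad y_j$ we have, on $\fsl_2$,
$$(y_i,y_j)\,w(a,b,c)=w(ua,b,c)+w(a,ub,c)+w(a,b,uc).$$
So $\bar\fc$ is an ideal. The $2\times2$ minors of the Gram matrix are proportional to the elements $w(y_i,y_j,[y_k,y_l])$ of $\bar\fc$. Hence $R/\bar\fc$ is a quotient of $\bigoplus_jS^{2j}(\C X)$.

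Take $|X|=3$. The space $\bar F(X)/\bar\fc^n\bar F(X)$ embeds in $R\bar F(X)/\bar\fc^nR\bar F(X)$. The latter has a finite filtration by finite $GL_3$-equivariant $R/\bar\fc$-modules. By Pieri's rule, $t_1$ is bounded on each of them.
\end{proof}

Now fix $k\ge0$. We filter $\fc^nM_k$ by the number of letters inside the factors $\omega$. Thus the $d$-th term of the filtration is the image of $\fc^nF^{k+1}(\Omega^k)_{\le d}$, where the subscript is the degree in the variables and $\fc^0=\C$. Denote the associated graded space by $\gr(\fc^nM_k)$, and put $G=(V\otimes H^{\otimes3})^{\otimes k}$.

\begin{lemma}\label{layer}
Let $n\ge0$.
\begin{enumerate}[(i)]
\item There is a surjection $\pi_n:\fc^n\bar F\otimes G\to\gr(\fc^nM_k)$, given on homogeneous elements by
$$f\otimes\bigotimes_{j=1}^k(v_j\otimes a_j\otimes b_j\otimes c_j)\mapsto f\prod_{j=1}^kv_j\,\omega(a_j,b_j,c_j).$$
\item The partitions occurring in $M_k$ have at most $6k+4$ rows, and $t_2$ is bounded on $M_k/\fc^nM_k$.
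\end{enumerate}
\end{lemma}

\begin{proof}
The following relations hold in $J$:
\begin{align}
0&=a[b,c]+b[c,a]+c[a,b],\label{r1}\\
v\,\omega(a,b,c)&=a\,\omega(v,b,c)+b\,\omega(a,v,c)+c\,\omega(a,b,v),\label{r2}\\
v\,\omega(v,[a,b],c)&=a\,\omega(v,[v,b],c)-b\,\omega(v,[v,a],c)-2[v,c]\,\omega(v,a,b).\label{r3}
\end{align}
The first two are expansions of determinants with a repeated row. For \eqref{r3} we may again take $v=1$ and exponentials for $a,b,c$. It then becomes the polynomial identity
$$(x_2-x_1)\kappa(x_1+x_2,x_3)=x_2\kappa(x_2,x_3)-x_1\kappa(x_1,x_3)-2x_3\kappa(x_1,x_2).$$

From \eqref{r1}, by induction on the degree of one factor, we get $F^2=VF$. So $F^{k+1}=V^kF$. Also $I_1(V\Omega)^k\subset I_{k+1}$. Hence the formula in (i) defines a surjection when $H$ is replaced by $L$.

For homogeneous elements of $V\Omega$, write $\equiv$ for congruence modulo $F_{\ge2}\Omega$. A term in $F_{\ge2}\Omega$ of the same total degree has fewer letters inside $\omega$, so it does not contribute to the associated graded space. Let $v\in V$, and let $a,b,c\in F$ be homogeneous with $\deg b\ge2$. By \eqref{r2}:

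\vskip 3pt
$(*)$ \emph{The alternation of $v\,\omega(a,b,c)$ over $v$ and those of $a,c$ which have degree one is $\equiv0$.}
\vskip 3pt

In particular $v\,\omega(a,b,c)\equiv0$ if $a,c\in F_{\ge2}$.

Suppose that $b\in[F_{\ge2},F_{\ge2}]$. Then $v\,\omega(v,b,c)\equiv0$ by \eqref{r3}. So $v\,\omega(a,b,c)$ is already skew, up to $\equiv$, in the arguments named in $(*)$. Hence it is $\equiv0$. This proves (i).

Next we show that
\begin{equation}\label{swap}
v\,\omega(a,[u,b],c)\equiv u\,\omega(a,[v,b],c),\qquad u,v\in V,\ b\in F_{\ge2}.
\end{equation}
By \eqref{r3} this holds when $a=v$. So the difference of the two sides is skew, up to $\equiv$, in $u$, $v$ and those of $a,c$ which have degree one. It is therefore a multiple of the alternation of the left side over these arguments, which is $\equiv0$ by $(*)$.

The space $H_{\ge2}$ is spanned by the elements $\ad u_1\cdots\ad u_i\,[y_1,y_2]$, and these are symmetric in $u_1,\dots,u_i\in V$. By \eqref{swap}, the value of $\pi_0$ is symmetric in all the letters $u$, from all $3k$ entries, together with $v_1,\dots,v_k$. Hence $\gr M_k$ is a quotient of a direct sum of $GL(V)$-modules
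$$\bar F\otimes S^iV\otimes V^{\otimes l},\qquad i\ge0,\ l\le6k.$$
The same holds for $M_k/\fc^nM_k$, with $\bar F/\fc^n\bar F$ in place of $\bar F$. Now (ii) follows from Lemma \ref{sltwo} and Pieri's rule.
\end{proof}

We are ready for the chain condition.

\begin{theorem}\label{relative}
The T-module $F$ is noetherian. Equivalently, every descending chain of subvarieties of $\var(\W_1)$ stabilizes.
\end{theorem}

\begin{proof}
By Proposition \ref{cofinal}, it suffices to show that each $M_k$ is noetherian. Fix a set $X$ of $6k+4$ variables, and put
$$\tilde R=R\oplus\bar\fc\oplus\bar\fc^2\oplus\cdots,\qquad
\mathcal E=\bigoplus_{n\ge1}\bar\fc^n\bar F(X)\otimes G(X).$$
By Lemma \ref{sltwo}, $\tilde R$ is the Rees algebra of an ideal. So it is finitely generated, and $\bigoplus_{n\ge1}\bar\fc^n\bar F(X)$ is a finite module over it. Let the $\eta_{a,j}$ act on $\mathcal E$ through the factor $G(X)$, where $V$ is regarded as $H/H_{\ge2}$. They commute with $\tilde R$. By Lemma \ref{meta}, $\mathcal E$ is noetherian over the algebra generated by $\tilde R$ and these operators.

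For a submodule $N\subset M_k$, let $\hat N^n$ be the preimage under $\pi_n$ of $\gr(N\cap\fc^nM_k)(X)$. The derivation $\eta_{a,j}$ raises the filtration by $j$. Only its action inside the factors $\omega$ survives in the associated graded space. Hence $\hat N^n$ is stable under $\eta_{a,j}$. By Lemma \ref{twist} we have $\fc N\subset N$, and therefore
\begin{equation}\label{cond}
\bar\fc\,\hat N^n\subset\hat N^{n+1}.
\end{equation}

Let $N_1\subset N_2\subset\cdots$ be submodules of $M_k$. The submodule of $\mathcal E$ generated by all the spaces $\hat N_i^m$ is finitely generated. So there are $i_0$ and $n$ such that it is generated by the $\hat N_{i_0}^m$ with $m<n$. For every $i$, \eqref{cond} gives
$$\hat N_i^n\subset\sum_{m<n}\bar\fc^{\,n-m}\hat N_{i_0}^m\subset\hat N_{i_0}^n .$$
Thus $(N_i\cap\fc^nM_k)(X)$ is constant for $i\ge i_0$. By Lemma \ref{layer}(ii) and the restriction principle, so is $N_i\cap\fc^nM_k$.

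Finally, $M_k/\fc^nM_k$ is finitely generated. It is noetherian by Lemma \ref{layer}(ii) and Theorem \ref{two}. So the images of the $N_i$ in this quotient stabilize as well, and the proof is complete.
\end{proof}

\section{Finite bases of identities}

To pass from Theorem \ref{relative} to the Specht property, we need to know that the T-ideal $T$ is finitely generated. We will bound the shapes of its generators, using the standard Koszul complex of an abelian Lie algebra.

The constructions $L,T,F,J$ are determined by their multilinear parts, and so they make sense for graded vector spaces with the usual sign rule. Let $E$ be a vector space of dimension $n\ge2$. Put $Z=\bigoplus_{j\ge1}\Lambda^jE$, where $\Lambda^jE$ has polynomial degree $j$ and homological degree $j-1$. The multiplication of $\Lambda^{\ge1}E^*$ defines the usual quadratic differential $\delta$ on $L(Z)$, with $\delta E=0$ and $\delta(u\wedge v)=\pm[u,v]$. It induces differentials on $T(Z)$, $F(Z)$ and $J(Z)$.

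Regard $y^{(i)}$ as the $i$-th derivative at $0$ of a generic vector field $y$, and give it \emph{weight} $i-1$. The subalgebra $\fn=z^2\C[z]$ of $\W_1$ acts on $J(Z)$ by the coadjoint action, commuting with $\delta$. Evaluation at $0$ is an $\fn$-invariant functional on $\W_1$. So $F(Z)$ consists of $\fn$-invariants of weight $-1$.

Let $B=C^*(\fn,J(Z))$ be the total complex, formed with the graded dual of $\fn$. Equivalently, $B$ is the cochain algebra of the graded Lie algebra $\fn\oplus(\W_1\otimes\Lambda^{\ge1}E^*)$. It is the free graded commutative algebra on the spaces $(\Lambda^jE)^{(i)}$, of homological degree $j-1$ and weight $i-1$. Here $i,j\ge0$, and $i\ge2$ if $j=0$. Let $B_n$ be the subcomplex of weight $-1$ and polynomial degree $n$.

\begin{lemma}\label{bott}
We have $H_i(B_n)=0$ for $i<0$, and $H_0(B_n)$ is a sum of copies of $\Lambda^nE$. If $n\ge6$ and $S_\lambda E$ occurs in $H_1(B_n)$, then either $\lambda$ has at least $n-1$ rows or $\lambda=(n-4,2,1,1)$.
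\end{lemma}

\begin{proof}
Define the \emph{order} to be the weight plus the polynomial degree. The generators of order zero form the space $E=(\Lambda^1E)^{(0)}$, and they are cycles. The generators of order $s\ge1$ are the spaces $(\Lambda^jE)^{(s+1-j)}$, $0\le j\le s+1$. The differential of a generator is quadratic. Its terms containing a factor from $E$ come from the bracket $[1,a]=a'$. Up to sign they form the Koszul map
\begin{equation}\label{kos}
(\Lambda^jE)^{(i)}\to E\otimes(\Lambda^{j-1}E)^{(i+1)}.
\end{equation}

The part of $B$ of order $n-1$ is a bounded complex of finite free graded $S(E)$-modules, and $B_n$ is its component of degree $n$. Its free generators have polynomial degree at most $2(n-1)$, since $j\le s+1\le2s$. Let $\mathcal B$ be the corresponding complex of sheaves on $\PP=\operatorname{Proj}S(E)$, twisted by $\cO(n)$. Its terms are sums of line bundles $\cO(e)$ with $e\ge2-n$, which have no higher cohomology. Hence
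$$H_i(B_n)=\mathbb H^{-i}(\PP,\mathcal B).$$

Filter $\mathcal B$ by the number $k$ of generators of positive order, $1\le k\le n-1$. Only the differential \eqref{kos} survives in the associated graded complex. So the generators of order $s$ give the truncated Koszul complex
$$\Lambda^{s+1}E\otimes\cO(-s-1)\to\cdots\to E\otimes\cO(-1)\to\cO .$$
Put $\cR=\ker(E\otimes\cO\to\cO(1))$. This complex is locally split. Its only homology is $\Lambda^{s+1}\cR\otimes\cO(-s-1)$, in homological degree $s$. Taking graded symmetric powers, we find that the $k$-th quotient of $\mathcal B$ has homology only in degree $n-1$. This homology is a sum of bundles $S_\rho\cR\otimes\cO(1-k)$, where $\rho$ is a partition of $n-1+k$. For $k=n-1$ it is $\Lambda^k(\Lambda^2\cR)\otimes\cO(1-k)$.

By Bott's theorem \cite[\S4.1]{We}, $H^p(\PP,S_\rho\cR\otimes\cO(1-k))$ is $S_\lambda E$ if the sequence
$$\lambda=(\rho_1-1,\dots,\rho_p-1,\ p+1-k,\ \rho_{p+1},\dots,\rho_{n-1})$$
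is non-increasing, and it is zero otherwise. Every constituent of $H_i(B_n)$ arises in this way with $p=n-1-i$. Moreover $\lambda$ is then a partition of $n$, because $B_n$ is a polynomial representation.

For $i<0$ we have $p>\dim\PP$. For $i=0$ we have $\lambda_n=n-k\ge1$, so $\lambda=(1^n)$. For $i=1$ we have $\lambda_{n-1}=n-1-k$, so $\lambda$ has at least $n-1$ rows unless $k=n-1$.

In the remaining case $\lambda_{n-1}=0$, so $\rho$ has exactly $n-2=k-1$ rows. The constituents of $\Lambda^k(\Lambda^2)$ are, in Frobenius notation,
$$(a_1-1,\dots,a_d-1\mid a_1,\dots,a_d),\qquad a_1>\dots>a_d\ge1,\quad\textstyle\sum a_j=k,$$
see \cite[\S2.3]{We}. Such a partition has $a_1+1$ rows. So $a_1=k-2$, $d=2$ and $a_2=2$. Thus $\rho=(k-2,3,2,2,1^{k-5})$ and $\lambda=(n-4,2,1,1)$.
\end{proof}

In cohomological degree zero, the next lemma says that the invariants of weight $-1$ are Lie polynomials. That case is known, see \cite{MS,DMS}.

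\begin{lemma}\label{quasi}
The inclusion $F(Z)_n\to B_n$ is a quasi-isomorphism for all $n\ge2$.
\end{lemma}

\begin{proof}
For a graded space $U$, let $Q(U)$ be the quotient by $F(U)$ of the weight $-1$ part of $C^*(\fn,J(U))$. For the differential of $\fn$-cochains we have $Q(U)=\bigoplus_mQ_m\otimes_{S_m}U^{\otimes m}$, where $Q_m$ is the multilinear part. Clearly $Q_0=Q_1=0$. We prove by induction that every $Q_n$ is acyclic.

Filter $B_n/F(Z)_n$ by the number of factors from $Z$, which $\delta$ raises by one. The part with $n$ factors is the subcomplex $Q_n\otimes_{S_n}E^{\otimes n}$. The other quotients are acyclic by induction. Since $F(Z)$ lies in non-negative homological degrees, for $q\ge0$ we obtain a surjection
$$H_{-q}(B_n)\to H_{-q}(B_n/F(Z)_n)=H^q(Q_n)\otimes_{S_n}E^{\otimes n}.$$
By Lemma \ref{bott}, $H^q(Q_n)=0$ for $q>0$, and $H^0(Q_n)$ is a sum of sign representations.

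An alternating multilinear element of $J$ of degree $n$ contains at least $\binom n2$ derivatives, while weight $-1$ means exactly $n-1$ derivatives. So such an element exists only for $n=2$, where it is a multiple of $[y_1,y_2]\in F$. Hence $H^0(Q_n)=0$. Thus $Q_n$ is acyclic, and so is $B_n/F(Z)_n$.
\end{proof}

For a T-ideal $\Gamma\subset L$, let $\Gamma^-$ be the submodule spanned by the elements $f([a,b],a_2,\dots,a_m)$, where $f\in\Gamma$ is multilinear and the arguments lie in $L$. Its homogeneous elements are consequences of elements of $\Gamma$ of smaller degree. The part of $\Gamma(Z)$ of homological degree one is spanned by the elements $f(u\wedge v,v_2,\dots,v_m)$ with $u,v,v_i\in E$. So $H_0(\Gamma(Z))=(\Gamma/\Gamma^-)(E)$. Since $H_0(L(Z)_n)=0$ for $n\ge2$, the long exact sequence gives a surjection
\begin{equation}\label{conn}
H_1\big((L/\Gamma)(Z)_n\big)\to(\Gamma/\Gamma^-)(E)_n .
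\end{equation}

\begin{proposition}\label{finite}
The T-ideal $T$ is finitely generated.
\end{proposition}

\begin{proof}
Let $T_n$ be generated by the identities of $\W_1$ of degree at most $n$. Suppose that $n\ge6$ and that a partition $\lambda$ of $n$ occurs in $T/T_{n-1}$. By \eqref{conn} and Lemmas \ref{bott} and \ref{quasi}, either $\lambda$ has at least $n-1$ rows or $t_1(\lambda)=4$.

A multilinear Lie polynomial of degree $n$ which is alternating in $n-1$ variables is a multiple of the standard Lie polynomial. It follows from \eqref{st}, so it lies in $T_5$. This excludes the first case. By Lemma \ref{one}, the second case is impossible for large $n$. Hence $T_n=T_{n-1}$ for all large $n$.
\end{proof}

Theorem \ref{relative} and Proposition \ref{finite} together give our main result.

\begin{theorem}\label{main}
The variety $\var(\W_1)$ has the Specht property. That is, every Lie algebra which satisfies the identities of $\W_1$ has a finite basis of identities.
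\end{theorem}

\noindent{\bf Remark.} Theorem \ref{main} holds over every field of characteristic zero. Indeed, $T$ is defined over $\mathbb Q$, and forming consequences commutes with extension of scalars. An infinite sequence of identities, none following from the previous ones, is defined over a countable subfield, which embeds in $\C$.

\vskip 5pt
The map \eqref{conn} also turns Theorem \ref{two} into a statement about arbitrary Lie algebras.

\begin{corollary}\label{cor}
If the diagrams in the cocharacter of a Lie algebra have a bounded number of boxes below the second row, then this Lie algebra has a finite basis of identities.
\end{corollary}

\begin{proof}
Let $\Gamma$ be its ideal of identities. The diagrams of $(L/\Gamma)(Z)$ in homological degree one are obtained from those of $L/\Gamma$ by removing one box and adding two. By \eqref{conn}, $t_2$ is bounded on $\Gamma/\Gamma^-$, and hence on $L/\Gamma^-$. By Theorem \ref{two}, $\Gamma$ has finitely many homogeneous generators modulo $\Gamma^-$. By induction on the degree, they generate $\Gamma$.
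\end{proof}

\noindent{\bf Example 1.} Let $A$ be any commutative associative algebra with a derivation, with bracket $[a,b]=ab'-a'b$. Every Lie subquotient of $A$ lies in $\var(\W_1)$, so it has a finite basis of identities. Free Novikov algebras embed in $J$ with the product $ab'$ \cite{DL}. So the same holds for the commutator algebra of any Novikov algebra and for all its Lie subalgebras.

\vskip 5pt
\noindent{\bf Example 2.} By \cite{PR}, a semiprime Lie algebra satisfying \eqref{st} lies in $\var(\W_1)$. Hence it has a finite basis of identities.

\vskip 5pt
\noindent{\bf Example 3.} Consider the subalgebra
$$\mathfrak g_k=\fsl_2\oplus\epsilon\W_1\oplus\dots\oplus\epsilon^k\W_1$$
of $\W_1\otimes\C[\epsilon]/(\epsilon^{k+1})$. All values of $\omega$ on $\mathfrak g_k$ are divisible by $\epsilon$, and $\omega(1,z,\epsilon z^3)=6\epsilon$. So $\mathfrak g_k$ satisfies $I_{k+1}$ but not $I_k$. These algebras generate a strictly increasing sequence of non-solvable proper subvarieties of $\var(\W_1)$, each with the Specht property.

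\vskip 5pt
We end by comparing Theorem \ref{main} with the theorem for Novikov algebras. It is shown in \cite{DIU} that a Novikov algebra with a nontrivial Novikov identity is solvable as a Lie algebra. So Novikov identities do not detect the subvarieties of Example 3, or any other proper subvariety containing $\fsl_2$. These are the subvarieties handled by the multiplication operators of Lemma \ref{twist}. Our arguments do not decide the Specht problem for $\var(\W_n)$ with $n\ge2$.

\end{document}
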